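\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\dB}{\mathrm d^{\mathcal B}}
\newcommand{\deB}{\delta^{\mathcal B}}
\newcommand{\WF}{\mathrm{WF}_{\!a}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}

\title[Mixed ray transform with conjugate points]{Generic uniqueness and sharp stability for the mixed ray transform in the presence of conjugate points}
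\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mixed ray transform of $k+\ell$ tensor fields is injective modulo its natural kernel, and satisfies a two-sided stability estimate, for an open and dense set of non-trapping metrics with strictly convex boundary. The dimension $n\geq3$ and the orders $k,\ell\geq0$ are arbitrary. Nothing is assumed about conjugate points or convex foliations. Trapped geodesics are also allowed, as long as every covector is conormal to a geodesic of finite length. To our knowledge the result is new even for the geodesic ray transform of functions.
\end{abstract}

\maketitle

\section{Introduction}

The mixed ray transform integrates a tensor field along a geodesic, after pairing some of its indices with the velocity and the others with a parallel polarization. It was introduced by Sharafutdinov \cite[Chapter 7]{Sh}, and on $4$-tensors it describes the first order effect of weak anisotropy on elastic shear waves. De Hoop, Saksala, Uhlmann and Zhai \cite{HSUZ} proved generic uniqueness and stability for $1+1$ and $2+2$ tensors on simple three-dimensional manifolds. We remove the simplicity assumption, the restrictions on the order and the dimension, and the loss of a derivative in the estimate.

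The simplest example is that of a compactly supported matrix field $f$ on $\R^n$, for which the data are
\[
\int_\R f^i_j(x+tv)\,\eta_iv^j\dd t,\qquad \eta\cdot v=0 .
\]
These integrals see neither scalar multiples of the identity nor Jacobian matrices of compactly supported vector fields. Both obstructions persist in general.

Let $M$ be a compact connected smooth manifold with boundary, of dimension $n\geq3$, and let $g$ be a metric for which $\partial M$ is strictly convex. Fix $k,\ell\geq0$. We regard a tensor $f\in S^kT_xM\otimes S^\ell T^*_xM$ as the polynomial
\[
f(\eta,v)=f^{i_1\dots i_k}_{j_1\dots j_\ell}\,\eta_{i_1}\cdots\eta_{i_k}v^{j_1}\cdots v^{j_\ell},\qquad \eta\in T^*_xM,\quad v\in T_xM .
\]
For $(x,v)$ in the unit sphere bundle $SM$, let $\tau(x,v)\in[0,\infty]$ be the total length of the maximal geodesic $\gamma=\gamma_{x,v}$ in $M$. If $(x,v)$ belongs to the set $\partial_+SM$ of inward pointing boundary vectors and $\tau(x,v)<\infty$, the \emph{mixed ray transform} is
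\[
L_gf(x,v,\eta)=L_{k,\ell}f(x,v,\eta)=\int_0^{\tau(x,v)}f_{\gamma(t)}(\eta(t),\dot\gamma(t))\dd t,\qquad \eta\cdot v=0,
\]
where $\eta(t)$ is the parallel transport of $\eta$. We view $L_gf(x,v)$ as an element of $S^k(v^\perp)$. The cases $k=0$ and $\ell=0$ are the longitudinal and the transverse ray transforms.

Multiples of the polynomial $q=\eta\cdot v$ are annihilated pointwise. Their orthogonal complement is the bundle $E_\ell$ of \emph{trace-free} tensors, for which the contraction of an upper index with a lower one vanishes. We set $E_{-1}=0$. Neither $E_\ell$ nor the projection $\mathcal B$ onto it depends on $g$. For a section $u$ of $E_{\ell-1}$ put
\[
\dB u=\mathcal B\,\mathrm d'u,\qquad (\mathrm d'u)(\eta,v)=(\nabla_vu)(\eta,v),
\]
and let $-\deB$ be the formal adjoint of $\dB$. Along a geodesic,
\begin{equation}\label{eq:ftc}
\frac{\mathrm d}{\mathrm dt}\,u(\eta(t),\dot\gamma(t))=(\dB u)(\eta(t),\dot\gamma(t)),
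\end{equation}
so $L_g\dB u=0$ when $u|_{\partial M}=0$. The transform is \emph{$s$-injective} if every $f\in L^2(M;E_\ell)$ in its kernel has the form $\dB u$ with $u\in H^1_0(M;E_{\ell-1})$. The \emph{solenoidal part} $f^s_M$ is the projection of $f$ onto the orthogonal complement of these potential fields.

The following results on $s$-injectivity are closest to ours.
\begin{itemize}
\item Simple manifolds, that is, non-trapping ones without conjugate points: $n=2$ \cite{HSZ}; under a curvature bound \cite{Sh}; generic metrics, for $(k,\ell)=(0,2)$ \cite{SU05} and for $n=3$, $k=\ell\in\{1,2\}$ \cite{HSUZ}.
\item Generic metrics for which every covector is conormal to a geodesic \emph{without conjugate points}, for $k=0$, under a topological condition \cite{SU08}. Non-convex boundaries and partial data are allowed there.
\item Generic metrics without conjugate points, with hyperbolic trapped set and spherical boundary, for $k=0$ \cite{CL}.
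\item Manifolds with a strictly convex foliation: $k=0$, $\ell\leq2$ \cite{UV,SUV}; $(k,\ell)=(1,0),(2,0),(1,1)$, and $(2,2)$ if $n=3$ \cite{UZ1,UZ2}.
\end{itemize}
Each of these either avoids geodesics with conjugate points or relies on a convex foliation. If the conjugate points are not singular, they add Fourier integral operators to the normal operator of the scalar transform, and under a canonical graph condition these can be of lower order \cite{SU12,HU}. We make no such assumptions.

\subsection*{Main result}
We say that $g$ satisfies the \emph{visibility condition} if $\partial M$ is strictly convex and for every $(x,\xi)\in SM$ there is a unit vector $v\perp\xi$ with $\tau(x,v)<\infty$. Let $\cV^m_T$ be the set of such $C^m$ metrics for which $v$ can always be chosen with $\tau(x,v)<T$, and for which $2\diam(M,g)<T$. Since $\tau$ is continuous, $\cV_T^m$ is open, and every $C^m$ metric satisfying the visibility condition lies in $\cV^m_T$ for large $T$.

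Fix $\kappa\in C_c^\infty((-2,2))$ with $\kappa=1$ on $[0,1]$, and set
\[
L^T_g=\alpha L_g,\qquad \alpha=\kappa(\tau/T).
\]
If $g$ is non-trapping and $T$ is large, then $L_g^T=L_g$. We extend $g$ to a slightly larger manifold $M_1$ (see Section \ref{ss:ext}), extend tensor fields by zero, and parametrize the geodesics by $\partial_+SM_1$. The \emph{normal operator} on $M_1$ is $\cN_g=(L^T_g)^*L^T_g$, where the adjoint refers to the Santal\'o measure.

\begin{theorem}\label{th:main}
Let $n\geq3$, $k,\ell\geq0$ and $T>0$. There is $m_0=m_0(n)$ such that, for $m_0\leq m\leq\infty$, the transform $L^T_g$, and hence $L_g$, is $s$-injective for all $g$ in an open and dense subset $\cG^m_T$ of $\cV^m_T$. Moreover, let $g_0\in\cG^m_T$, fix a $C^m$ extension of $g_0$, and let $M_1$ be sufficiently close to $M$. Then there is $C>0$ such that
\begin{equation}\label{eq:main}
\|f^s_M\|_{L^2(M)}\leq C\|\cN_gf\|_{H^1(M_1)}\leq C^2\|L^T_gf\|_{H^{1/2}(\partial_+SM_1)}\leq C^3\|f^s_M\|_{L^2(M)}
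\end{equation}
for all $f\in L^2(M;E_\ell)$ and all $g$ in a $C^{m_0}(M_1)$-neighborhood of $g_0$.
\end{theorem}

\begin{corollary}\label{co:main}
Let $n\geq3$, $k,\ell\geq0$ and $m_0\leq m\leq\infty$.
\begin{enumerate}
\item[(a)] For an open and dense set of non-trapping $C^m$ metrics with strictly convex boundary, $L_{k,\ell}$ is $s$-injective and \eqref{eq:main} holds with $\alpha=1$.
\item[(b)] The simple $C^m$ metrics for which $L_{k,\ell}$ is $s$-injective form an open and dense subset of all simple ones. This set contains the analytic simple metrics, and \eqref{eq:main} holds on it with $\alpha=1$.
\end{enumerate}
\end{corollary}

The main theorem of \cite{HSUZ} follows from the case $n=3$, $k=\ell\in\{1,2\}$ of part (b), because the $\tilde H^2$ norm used there dominates the $H^1$ norm. For the longitudinal transform on simple manifolds, sharp estimates of the type \eqref{eq:main} are due to Stefanov \cite{St} and Assylbekov and Stefanov \cite{AS}.

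The assumption $n\geq3$ cannot be dropped, since on surfaces conjugate points destroy Sobolev stability already for functions \cite{MSU,KRS}. The visibility condition is necessary for \eqref{eq:main}, see Remark \ref{re:vis}. Theorem \ref{th:main} is a generic statement. It does not decide whether every simple metric is $s$-injective, and it does not replace \cite{UZ1,UZ2}, which apply to every metric in their class.

\subsection*{Outline of the proof}
As in \cite{HSUZ}, the frame of the argument is that of Stefanov and Uhlmann \cite{SU05}: a Fredholm estimate gives openness, and analytic metrics give density. In Section \ref{se:dec} we derive all the algebra we need from the irreducibility of $q$.

Conjugate points are handled in Sections \ref{se:tame} and \ref{se:normal}. It is known \cite{SU12,HU,MST} that a conjugate point interferes with the singularity $(x,\xi)$ only if $\xi$ itself lies in the kernel of the differential of $\exp_x$. We show that, for an open and dense set of metrics and for \emph{every} $(x,\xi)$, this happens on a quantitatively small set of geodesics. It follows that $\cN_g$ is a pseudodifferential operator ($\Psi$DO) of order $-1$ plus an operator that gains more than one derivative, whatever the type of the caustics. In particular $\cN_g\colon L^2\to H^1$ is norm continuous in $g$, although the caustics move. Section \ref{se:stab} contains the Fredholm estimate, Section \ref{se:an} treats analytic metrics, and Section \ref{se:gen} completes the proof.

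\section{Trace-free tensor fields and their decomposition}\label{se:dec}

\subsection{Algebraic preliminaries}
For a unit vector $v$, let $\Pi_vf\in S^k(v^\perp)$ be the restriction of $f(\cdot,v)$ to $\{\eta:\eta\cdot v=0\}$. For a covector $\xi$, define $i_\xi\colon E_{\ell-1}\to E_\ell$ by $i_\xi u=\mathcal B((\xi\cdot v)u)$, and let $j_\xi$ be its adjoint. In any chart, $\dB$ is the constant coefficient operator $i_\partial$ plus a term of order zero. We identify vectors and covectors through $g$ when convenient.

\begin{lemma}\label{le:alg}
Let $f\in E_\ell$.
\begin{enumerate}
\item[(a)] The map $i_\xi$ is injective for every $\xi\in\C^n\setminus0$.
\item[(b)] If $\Pi_vf=0$ for a non-empty open set of unit vectors $v$, then $f=0$.
\item[(c)] Let $\xi\neq0$ be real. If $j_\xi f=0$, and $\Pi_vf=0$ for $v$ in a non-empty open subset of the unit sphere of $\xi^\perp$, then $f=0$.
\end{enumerate}
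\end{lemma}

\begin{proof}
For $2\leq p\leq n$ the quadratic form $q_p=\eta_1v^1+\dots+\eta_pv^p$ has rank at least four, so it is irreducible over $\C$. If $i_\xi u=0$, then $q=q_n$ divides $(\xi\cdot v)u$, and hence it divides $u$. As $u$ is trace-free, $u=0$.

Suppose that a polynomial $P(\eta,v^1,\dots,v^p)$ vanishes at all real zeros of $q_p$ with $v$ in a non-empty open subset of $\R^p$. Division in the variable $\eta_1$ gives $(v^1)^aP=q_pP_1+P_2$, with $P_2$ independent of $\eta_1$. Where $v^1\neq0$ we can solve $q_p=0$ for $\eta_1$. Thus $P_2$ vanishes on an open set, so $P_2=0$ and $q_p$ divides $P$. The case $p=n$ gives (b).

For (c), choose coordinates with $\xi\cdot v=v^n$ and take $p=n-1\geq2$. Then $f|_{v^n=0}=q_{n-1}P_3$, so $v^n$ divides $f-qP_3$. Therefore $f$ lies in the range of $i_\xi$, which is orthogonal to $\ker j_\xi$.
\end{proof}

\subsection{The extended manifold}\label{ss:ext}
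We embed $M$ in a closed real analytic manifold $\tM$ and extend the metrics to $\tM$. With a continuous linear extension operator this can be done continuously near any given extended metric. Write $M=\{\rho\leq0\}$, where $\rho$ is smooth, and put $M_{(c)}=\{\rho\leq c\}$. By strict convexity we can choose $\rho$ and $c_2>0$ so that $\mathrm d\rho\neq0$ and $\nabla^2\rho>0$ on $\{0\leq\rho\leq c_2\}$, for all metrics near a given one. We set $M_2=M_{(c_2)}$ and $M_1=M_{(c_1)}$, where $0<c_1<c_2$ is small.

A maximal geodesic of $M_2$ meets each $M_{(c)}$, $0\leq c\leq c_2$, in a single interval of times, possibly empty. We extend $\tau$ to $SM_2$ as the length of the part that lies in $M$. Then $\tau$ is a continuous $[0,\infty]$-valued function of $(g,x,v)$. Where $0<\tau<\infty$ it is as regular as the flow, because the geodesic crosses $\partial M$ transversally. Since $\kappa=1$ on $[0,1]$, the function $\alpha$ is as regular as the flow everywhere. If $x\in M_2\setminus M$ and $\xi\in T_x\tM$, a geodesic through $x$ orthogonal to $\xi$ and $\nabla\rho$ misses $M$. Thus for $g\in\cV^m_T$,
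\begin{equation}\label{eq:vis}
\text{for every }(x,\xi)\in SM_2\text{ there is a unit }v\perp\xi\text{ with }\tau(x,v)<T .
\end{equation}

Sobolev and $C^m$ norms are defined with a fixed atlas. On compact sets the exponential map, its differential, the parallel transport and $\alpha$ depend continuously in $C^{m-3}$ on $g\in C^m$. The number of their derivatives used below depends only on $n$, and this determines $m_0$. Neighborhoods of metrics refer to the $C^{m_0}$ topology.

\subsection{The decomposition}
A theorem of Smith \cite{Sm} states the following. If a homogeneous first order system $P(\partial)$ with constant coefficients has injective symbol at every $\xi\in\C^n\setminus0$, then $\|u\|_{H^1}\leq C(\|Pu\|_{L^2}+\|u\|_{L^2})$ on bounded Lipschitz domains. By Lemma \ref{le:alg}(a) and a partition of unity we obtain the Korn inequality
\begin{equation}\label{eq:korn}
\|u\|_{H^1(D)}\leq C\big(\|\dB u\|_{L^2(D)}+\|u\|_{L^2(D)}\big),\qquad u\in H^1(D;E_{\ell-1}),
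\end{equation}
for every compact $D\subset\tM$ with smooth boundary.

\begin{lemma}\label{le:dec}
Let $g\in\cV_T^m$, and let $D$ be $M$ or $M_1$. Every $f\in L^2(D;E_\ell)$ has a unique decomposition $f=f^s_D+\dB u$ with $\deB f^s_D=0$ and $u\in H^1_0(D;E_{\ell-1})$. The maps $f\mapsto u$ and $f\mapsto f_D^s$ are bounded and depend continuously on $g$ in the operator norm.
\end{lemma}

\begin{proof}
Let $u\in H_0^1$ and $\dB u=0$. By \eqref{eq:ftc}, $\Pi_vu(x)=0$ for almost all $(x,v)$ with $\tau<\infty$. So $u=0$ by \eqref{eq:vis} and Lemma \ref{le:alg}(b). Now \eqref{eq:korn} and Rellich's theorem give $\|u\|_{H^1}\leq C\|\dB u\|_{L^2}$ on $H^1_0$. Hence $\deB\dB\colon H^1_0\to H^{-1}$ is an isomorphism, and $u=(\deB\dB)^{-1}\deB f$. The operators $\dB\colon H_0^1\to L^2$ and $\deB\colon L^2\to H^{-1}$ are norm continuous in $g$.
\end{proof}

\section{Conjugate points of a generic metric}\label{se:tame}

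For $\xi,w\in T_x\tM$, $\xi\neq0$, we put
\[
F(w)=F_{x,\xi}(w)=\mathrm d_w\exp_x(\xi),
\]
and we read $F$ in a chart near $\exp_xw$. Then $J(t)=tF(tw)$ is the Jacobi field along $\gamma(t)=\exp_x(tw)$ with $J(0)=0$ and $J'(0)=\xi$. The Gauss lemma says that
\begin{equation}\label{eq:gauss}
\langle F(w),\dot\gamma(1)\rangle=\langle\xi,w\rangle .
\end{equation}
At a zero $w$ of $F$ we therefore have $w\neq0$, $w\perp\xi$, and
\begin{equation}\label{eq:rank}
0\neq \mathrm dF(w)=J'(1)\perp\dot\gamma(1),\qquad \langle \mathrm dF(\xi),\dot\gamma(1)\rangle=|\xi|^2 ,
\end{equation}
where $\mathrm dF$ is the differential at $w$. So $\mathrm dF$ has rank at least two at its zeros. We shall ask that $F$ vanish to bounded order in the remaining directions.

Let $\Omega_g(M_{(c)})\subset T\tM$ consist of the zero vectors over $M_{(c)}$ and of all $(x,w)$, $w\neq0$, such that $\exp_x([0,1]w)\subset M_{(c)}$ and $\tau(x,w/|w|)\leq2T$. This set is compact and upper semicontinuous in $(g,c)$. It is invariant under the involution $\iota(x,w)=(\gamma(1),-\dot\gamma(1))$.

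\begin{definition}\label{de:tame}
A \emph{degeneracy} of $g$ is a tuple $P=(x,w,\xi,\nu,t(\cdot))$ such that
\begin{equation}\label{eq:deg}
F_{x,\xi}\big(t(\theta)(w+\theta\nu)\big)=O(\theta^{12}),\qquad\theta\to0 .
\end{equation}
Here $(x,w)\in\Omega_g(M)$, the vectors $\xi,\nu\in T_x\tM$ have unit length, $\nu$ is orthogonal to $w$ and $\xi$, and $t(\theta)$ is a real polynomial of degree at most $11$ with $t(0)=1$. A metric without degeneracies is called \emph{tame}.
\end{definition}

Metrics without conjugate points are tame, as $F$ then has no zeros in $\Omega_g(M)$.

\subsection{Tame metrics are generic}
The proof is a transversality argument of the kind used for closed geodesics in \cite{KT}.

\begin{proposition}\label{pr:tame}
The tame metrics form a $C^{m_0}$-open and $C^m$-dense subset of $\cV^m_T$.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} Let $g_i\to g$, and let $P_i$ be a degeneracy of $g_i$. Along a subsequence, $(x_i,w_i,\xi_i,\nu_i)\to(x,w,\xi,\nu)$, with $(x,w)\in\Omega_g(M)$ and $F(w)=0$. By \eqref{eq:rank}, some component $F^a$ satisfies $\partial_tF^a(tw)\neq0$ at $t=1$. For large $i$, \eqref{eq:deg} forces $t_i(\cdot)$ to be the Taylor polynomial of the implicit function defined by $F^a_i(t(w_i+\theta\nu_i))=0$. Hence $t_i(\cdot)$ converges as well, and the limit of $P_i$ is a degeneracy of $g$. This proves openness. It also shows that the set $\mathcal D$ of degeneracies of $g$ is compact, and that the degeneracies of nearby metrics lie near $\mathcal D$.

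\emph{Step 2: perturbing one degeneracy.} To prove density we may assume that $g$ is smooth. Let $P\in\mathcal D$ and $\gamma(t)=\exp_x(tw)$. Since $\gamma$ leaves $M_2$, it is not periodic in $M$, so it has only finitely many self-intersections on $[0,1]$. Choose a short compact interval $I\subset(0,1)$, close to $0$, such that $\gamma|_{[0,1]}$ passes through each point of $\gamma(I)$ only once. Use normal coordinates $y$ at $x$ associated with an orthogonal basis beginning with $w,\nu,\xi$. For small $t$, the geodesic $\gamma_{\theta,\sigma}(t)=\exp_x(t(w+\theta\nu+\sigma\xi))$ is $(t,t\theta,t\sigma,0,\dots,0)$.

Let $0\leq j\leq11$, $\beta\in C_c^\infty(I)$, and $\omega=\sum_{a\geq2}\omega_a\mathrm dy^a$ with constant $\omega_a$. The polynomial
\[
Q=\frac{\omega_2}{j+1}(y^2)^{j+1}y^3+(y^2)^j\Big(\frac{\omega_3}{2}(y^3)^2+\sum_{a\geq4}\omega_ay^3y^a\Big)
\]
is homogeneous of degree $j+2$, and $\mathrm d(\partial_3Q)=(y^2)^j\omega$ where $y^3=\dots=y^n=0$. Let $\phi$ be $\beta(y^1)Q$, cut off to a thin tube around $\gamma(I)$, and let $g_s=e^{2s\phi}g$. The $s$-derivative $Z$ of $\gamma_{\theta,\sigma}$ at $s=0$ has zero initial data and solves
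\[
Z''+R(Z,\dot\gamma_{\theta,\sigma})\dot\gamma_{\theta,\sigma}=|\dot\gamma_{\theta,\sigma}|^2\nabla\phi-2\,\mathrm d\phi(\dot\gamma_{\theta,\sigma})\dot\gamma_{\theta,\sigma}.
\]
The right-hand side equals $|w|^2\beta\nabla Q+O(|(\theta,\sigma)|^{j+2})$. Thus the Taylor expansion of $Z$ in $(\theta,\sigma)$ starts in degree $j+1$. The coefficient $Y$ of $\theta^j\sigma$ is the vector field along $\gamma$ with
\[
Y''+R(Y,\dot\gamma)\dot\gamma=|w|^2t^{j+1}\beta(t)\,\omega^\sharp,\qquad Y(0)=Y'(0)=0 .
\]
Since $F(t(w+\theta\nu))=t^{-1}\partial_\sigma\gamma_{\theta,\sigma}(t)|_{\sigma=0}$, we get
\begin{equation}\label{eq:var}
\partial_s|_{s=0}\,F\big(t(\theta)(w+\theta\nu)\big)=\theta^jY(1)+O(\theta^{j+1}).
\end{equation}

We claim that the vectors $Y(1)$ span $\dot\gamma(1)^\perp$ as $\beta$ and $\omega$ vary. They lie in this space because $\omega(\dot\gamma)=0$. Given $0\neq a\perp\dot\gamma(1)$, let $Y_a$ be the Jacobi field with $Y_a(1)=0$ and $Y_a'(1)=a$. Integration by parts gives
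\[
\langle Y(1),a\rangle=-|w|^2\int t^{j+1}\beta(t)\,\omega(Y_a(t))\dd t .
\]
The field $Y_a$ is normal to $\gamma$ and has isolated zeros. So the integral is non-zero for suitable $\omega$ and $\beta$, and the claim follows.

\emph{Step 3: counting dimensions.} Let $P$ range over the manifold of all tuples $(x,w,\xi,\nu,t(\cdot))$ with $t(0)=1$, with no constraint on the vectors. Its dimension is $4n+11$. For $g_s=\exp(2\sum_{i=1}^Ns_i\phi_i)g$, let $\Phi(s,P)$ be the list of Taylor coefficients of orders $0,\dots,11$ of the left-hand side of \eqref{eq:deg}, in a local chart. By the triangular form of \eqref{eq:var} and the compactness of $\mathcal D$, we can choose $\phi_1,\dots,\phi_N$ so that $\partial_s\Phi$ has rank at least $12(n-1)$ at each point of $\{0\}\times\mathcal D$. Near this set the zeros of $\Phi$ lie in finitely many submanifolds of dimension
\[
N+4n+11-12(n-1)=N+23-8n<N .
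\]
Their projections to the $s$-space have measure zero. By Step 1, $g_s$ is tame for almost every small $s$.
\end{proof}

\subsection{A sublevel set estimate}
Let $(x,\xi)\in SM$. We call a unit vector $v\perp\xi$ a \emph{good direction} for $(x,\xi)$ if $\tau(x,v)<T$ and the Jacobi field with $J(0)=0$, $J'(0)=\xi$ has no other zero on the maximal geodesic $\gamma_{x,v}$ in $M$. This geodesic may still contain points conjugate to $x$.

\begin{lemma}\label{le:sub}
Let $g_0\in\cV_T^m$ be tame. There are a compact neighborhood $\mathcal K\subset T\tM$ of $\Omega_{g_0}(M)$ and $C>0$ such that
\begin{equation}\label{eq:sub}
\big|\{w:(x,w)\in\mathcal K,\ |F_{x,\xi}(w)|\leq\eps\}\big|\leq C\eps^{2+\frac1{11}}
\end{equation}
for all $g$ near $g_0$, all $(x,\xi)\in S\tM$ and all $\eps>0$. Moreover, for $g_0$ every $(x,\xi)\in SM$ has a good direction.
\end{lemma}

\begin{proof}
By compactness it suffices to prove \eqref{eq:sub} near a triple $(x,w,\xi)$ with $(x,w)\in\Omega_{g_0}(M)$ and $F(w)=0$. As $n\geq3$, there is a unit vector $\nu$ orthogonal to $w$ and $\xi$. Write the vectors near $w$ as
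\[
t(w+\theta\nu+\theta')+b\xi,\qquad \theta'\perp w,\nu,\xi .
\]
By \eqref{eq:rank}, two components of $F$, say $F^1$ and $F^2$, can replace $(t,b)$ as coordinates. Consider the $\theta$-axis of the coordinates $(F^1,F^2,\theta,\theta')$. If $F=O(\theta^{12})$ on this axis, then $b=O(\theta^{12})$ there by \eqref{eq:gauss}, and we obtain a degeneracy. Hence $\partial_\theta^jF^a\neq0$ at the origin, for some $a$ and some $1\leq j\leq11$.

For all nearby $(g,x,\xi)$ the functions $(F^1,F^2,\theta,\theta')$ are still coordinates on a fixed box, and $|\partial^j_\theta F^a|\geq c>0$ on it. On each $\theta$-interval of the box, the set where $|F^a|\leq\eps$ has measure at most $C\eps^{1/j}$, by the one-dimensional sublevel set estimate (see \cite{CCW}). Integrating over $\theta'$ and $|F^1|,|F^2|\leq\eps$ gives \eqref{eq:sub}.

Return to the original $(g_0,x,\xi)$. By Rolle's theorem, for each $\theta'$ the box contains at most $j$ zeros of $F$. They have $b=0$, so their directions are determined by $(\theta,\theta')$. Thus the directions of the zeros of $F$ in $\Omega_{g_0}(M)$ form a null set in the unit sphere of $\xi^\perp$. Almost every $v$ in the non-empty open set $\{\tau<T\}$ of this sphere is therefore good.
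\end{proof}

\section{The normal operator of a tame metric}\label{se:normal}

Let $g_0\in\cV^m_T$ be tame. Choose an open set $\mathcal O\supset\Omega_{g_0}(M)$ such that $\overline{\mathcal O}$ and $\iota(\overline{\mathcal O})$ lie in the interior of $\mathcal K$, and such that the geodesic segments given by $\overline{\mathcal O}$ lie in the interior of $M_2$. Take $M_1$ so close to $M$ that $\Omega_{g_0}(M_1)\subset\mathcal O$, and choose $\psi\in C_c^\infty(\mathcal O)$ equal to $1$ near $\Omega_{g_0}(M_1)$. These properties persist for $g$ near $g_0$.

Santal\'o's formula gives, for $f\in L^2(M_1;E_\ell)$ and $x\in M_1$,
\begin{equation}\label{eq:N}
\cN_gf(x)=2\int_{S_x\tM}\int_0^\infty\psi(x,tv)\,\alpha(x,v)^2\,\Pi_v^*\,\mathcal T^{0,t}\,\Pi_{\dot\gamma(t)}f(\gamma(t))\dd t\dd v .
\end{equation}
Here $\gamma=\gamma_{x,v}$, and $\mathcal T^{0,t}$ is the parallel transport from $\gamma(t)$ to $x$. The factor $\psi$ selects exactly the right segments, since a segment in $M_2$ with both ends in $M_1$ lies in $M_1$. We use \eqref{eq:N} to define $\cN_g$ on all of $\tM$. Let $\psi_0$ be a cutoff to a small neighborhood of the zero section, equal to $1$ near it. Inserting $\psi_0$ and $1-\psi_0$ in \eqref{eq:N}, we write
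\[
\cN_g=\cN_g^0+\cN_g^1 .
\]

\subsection{The pseudodifferential part}

\begin{lemma}\label{le:N0}
The operator $\cN^0_g\colon L^2\to H^1$ is bounded and norm continuous in $g$ near $g_0$. For $\chi\in C^\infty(\tM)$, the commutator $[\cN^0_g,\chi]\colon L^2\to H^1$ is compact. For $h$ supported in $M_1$,
\begin{equation}\label{eq:ell}
\|h\|_{L^2}\leq C_0\big(\|\cN^0_gh\|_{H^1}+\|\deB h\|_{H^{-1}}\big)+C_g\|h\|_{H^{-1/2}},
\end{equation}
where the norms are taken on $\tM$.
\end{lemma}

\begin{proof}
In a chart, the substitution $\gamma_{x,v}(t)=x+r\omega$ shows that $\cN^0_g$ is a finite sum of operators
\begin{equation}\label{eq:polar}
f\mapsto\int_{S^{n-1}}\int_0^\infty K(x,r,\omega)f(x+r\omega)\dd r\dd\omega ,
\end{equation}
where $K$ has fixed compact support and depends continuously on $g$ in $C^{m_0-4}$. For smooth $K$ this is a $\Psi$DO of order $-1$. By the closed graph theorem, its norm from $L^2$ to $H^1$ is at most $C\|K\|_{C^j}$ for some $j=j(n)$. The bound extends to $K\in C^j$ by approximation, which proves the first claim. The commutator has order $-2$ if $g$ is smooth, and in general it is a norm limit of such operators.

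For smooth $g$, the principal symbol of $\cN_g^0$ over $M_1$ satisfies
\[
\langle\sigma(x,\xi)f,f\rangle=\frac{2\pi}{|\xi|}\int_{S_x\tM\cap\xi^\perp}\alpha(x,v)^2|\Pi_vf|^2\dd v .
\]
By \eqref{eq:vis} and Lemma \ref{le:alg}(c), the pair $(\sigma(x,\xi),j_\xi)$ is injective. This expression is continuous in $(g,x,\xi)$, also at non-smooth $g$, so on $|\xi|=1$ we have a lower bound that is uniform near $g_0$. G\aa rding's inequality gives \eqref{eq:ell} for smooth $g$, with $C_0$ independent of $g$. For general $g$, apply this to a smooth metric so close to $g$ that the changes in $\cN^0_g$ and $\deB$ have norms below $1/(4C_0)$, and absorb them in the left-hand side. This doubles $C_0$.
\end{proof}

\subsection{The contribution of the conjugate points}
We estimate $\cN_g^1$ with wave packets, in the manner of \cite{CF}. This requires no information on the structure of its canonical relation.

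\begin{proposition}\label{pr:N1}
The operator $\cN^1_g\colon L^2\to H^{1+\frac1{23}}$ is bounded, uniformly for $g$ near $g_0$. As an operator from $L^2$ to $H^1$ it is compact and norm continuous in $g$.
\end{proposition}

\begin{proof}
Write $z=(x',w)\in T\tM$, $\pi(z)=x'$ and $p(z)=\exp_{x'}w$. Both $\pi$ and $p=\pi\circ\iota$ are submersions. After a partition of unity, we have to estimate scalar forms
\[
B(f,h)=\int_{\R^{2n}}b(z)f(p(z))\overline{h(\pi(z))}\dd z,\qquad f,h\in L^2(\R^n),
\]
where $b$ has small support in $\mathcal O$ and the maps are read in charts. The form $B$ is bounded on $L^2\times L^2$. We shall prove that
\begin{equation}\label{eq:dyadic}
|B(f,h)|\leq C\lambda^{-1-\frac1{22}}\|f\|_{L^2}\|h\|_{L^2}\quad\text{if }\supp\hat h\subset\{\lambda\leq|\cdot|\leq2\lambda\},\ \lambda\geq4 .
\end{equation}
Summation over dyadic $\lambda$ then gives the first claim.

Fix a Schwartz function $\varphi$ with $\|\varphi\|_{L^2}=1$ and with $\hat\varphi$ supported in the unit ball. Let
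\[
\varphi_{y,\zeta}(x)=\lambda^{n/4}e^{\ii\lambda\zeta\cdot x}\varphi(\sqrt\lambda(x-y)).
\]
The map $f\mapsto(f,\varphi_{y,\zeta})$ is an isometry into $L^2((\lambda/2\pi)^n\mathrm dy\,\mathrm d\zeta)$. Also $(h,\varphi_{x,\xi})=0$ unless $\frac12\leq|\xi|\leq\frac52$. So it suffices to apply Schur's test to the kernel $B(\varphi_{y,\zeta},\varphi_{x,\xi})$, restricted to such $\xi$.

This kernel is an oscillatory integral with phase $\lambda(\zeta\cdot p(z)-\xi\cdot\pi(z))$. Put
\[
G(z)=\mathrm dp^T\zeta-\mathrm d\pi^T\xi .
\]
Since $p$ is a submersion, $|\zeta|\leq C(1+|G|)$, so the $z$-derivatives of $G$ are $O(1+|G|)$. The operator $(1+\lambda|G|^2)^{-1}(1-\ii G\cdot\partial_z)$ reproduces the exponential. In the variable $\sqrt\lambda z$, its coefficients and their derivatives are $O(\langle\sqrt\lambda G\rangle^{-1})$, where $\langle a\rangle=(1+|a|^2)^{1/2}$. Integrating by parts $n+4$ times, we get
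\begin{equation}\label{eq:packet}
|B(\varphi_{y,\zeta},\varphi_{x,\xi})|\leq C\lambda^{n/2}\int_{\supp b}\frac{\mathrm dz}{\langle\sqrt\lambda(\pi(z)-x)\rangle^{n+1}\langle\sqrt\lambda(p(z)-y)\rangle^{n+1}\langle\sqrt\lambda G\rangle^{n+4}} .
\end{equation}

In the coordinates $(x',w)$ we have $G=(\partial_{x'}p^T\zeta-\xi,\ \partial_wp^T\zeta)$. Let $\iota(z)=(y',w')$. Since the Wronskian of two Jacobi fields is constant, the adjoint of $\mathrm d_w\exp_{x'}$ is $\mathrm d_{w'}\exp_{y'}$. This gives the first of the inequalities
\begin{align}
|G|&\geq c\big(|\xi-\partial_{x'}p^T\zeta|+|F_{y',\zeta}(w')|\big),\label{eq:G1}\\
|G|&\geq c\big(|\zeta-\partial_{y'}\pi^T\xi|+|F_{x',\xi}(w)|\big),\label{eq:G2}
\end{align}
and the same computation in the coordinates $(y',w')$ gives the second. Splitting dyadically in the size of $F$ and using \eqref{eq:sub}, we find for any $c>0$ that
\begin{equation}\label{eq:fiber}
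\int_{\{w:(x',w)\in\mathcal K\}}\langle\sqrt\lambda F_{x',\xi}(w)\rangle^{-3}\dd w\leq C\lambda^{-1-\frac1{22}},\qquad|\xi|\geq c .
\end{equation}

Fix $(x,\xi)$ and integrate \eqref{eq:packet} against $\lambda^n\mathrm dy\,\mathrm d\zeta$. By \eqref{eq:G2} and \eqref{eq:fiber}, the result is at most
\[
C\lambda^{n/2}\int_{\supp b}\langle\sqrt\lambda(x'-x)\rangle^{-n-1}\langle\sqrt\lambda F_{x',\xi}(w)\rangle^{-3}\dd w\dd x'\leq C\lambda^{-1-\frac1{22}} .
\]
Next fix $(y,\zeta)$ and integrate against $\lambda^n\mathrm dx\,\mathrm d\xi$. If $|\zeta|\geq c$, the same argument applies, with \eqref{eq:G1} and the variables $(y',w')\in\mathcal K$. If $|\zeta|<c$ and $c$ is small, then $|G|\geq\frac14$. Three powers of $\langle\sqrt\lambda G\rangle^{-1}$ then give the better bound $C\lambda^{-3/2}$. This proves \eqref{eq:dyadic}.

Compactness follows from Rellich's theorem. By the uniform bound, the output frequencies above $\lambda$ contribute at most $C\lambda^{-1/23}$ to the norm from $L^2$ to $H^1$. Changing variables by $\iota$, so that the argument of $f$ does not depend on the metric, we see that
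\[
|B_g(f,h)-B_{g'}(f,h)|\leq o(1)\|f\|_{L^2}\|h\|_{C^1},\qquad g'\to g .
\]
This controls the frequencies below any fixed $\lambda$, and norm continuity follows.
\end{proof}

\section{Stability estimates}\label{se:stab}

We keep the notation of Section \ref{se:normal}. The use of Korn's inequality in the exterior of $M$ to avoid a loss of derivatives comes from \cite{St}.

\begin{theorem}\label{th:fred}
Let $g\in\cV^m_T$ be tame. Then the solenoidal fields in the kernel of $L^T_g$ form a finite dimensional space. If $L^T_g$ is $s$-injective, then
\begin{equation}\label{eq:stab}
\|f^s_M\|_{L^2(M)}\leq C\|\cN_gf\|_{H^1(M_1)},\qquad f\in L^2(M;E_\ell).
\end{equation}
\end{theorem}

\begin{proof}
In this proof $K$ denotes a compact operator from $L^2(M)$ to a Hilbert space, which may change from line to line. Write $f=h+\dB u$ on $M_1$ as in Lemma \ref{le:dec}, and extend $h$ by zero. Then $\cN_gh=\cN_gf$ and $\deB h=0$ in the interior of $M_1$. Let $M'=M_{(c_1/2)}$, and let $\chi\in C_c^\infty(M_1^{int})$ be equal to $1$ on $M'$. We have
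\[
\cN^0_g(\chi h)=\chi\cN_gf-\chi\cN^1_gh+[\cN^0_g,\chi]h,\qquad \deB(\chi h)=[\deB,\chi]h .
\]
Lemma \ref{le:N0} and Proposition \ref{pr:N1} give
\[
\|h\|_{L^2(M')}\leq C\|\cN_gf\|_{H^1(M_1)}+\|Kf\| .
\]
On $D=M'\setminus M^{int}$ we have $\dB u=-h$, and the map $f\mapsto u\in L^2$ is compact. By \eqref{eq:korn}, $\|u\|_{H^1(D)}$ satisfies a bound of the same form. Extend $u|_D$ to $u'\in H^1(M')$ by a bounded extension operator. Then $u-u'\in H^1_0(M)$, and $f=h+\dB u'+\dB(u-u')$ on $M$. As $f\mapsto f^s_M$ is an orthogonal projection,
\[
\|f^s_M\|_{L^2(M)}\leq C\|h+\dB u'\|_{L^2(M)}\leq C\|\cN_gf\|_{H^1(M_1)}+\|Kf\| .
\]
Hence the restriction of $\cN_g$ to solenoidal fields has finite dimensional kernel and closed range in $H^1(M_1)$. Both claims follow, since $(\cN_gf,f)=\|L^T_gf\|^2$ and $\cN_gf=\cN_gf^s_M$.
\end{proof}

\begin{lemma}\label{le:half}
The second and third inequalities in \eqref{eq:main} hold uniformly for $g$ near $g_0$.
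\end{lemma}

\begin{proof}
Use local coordinates $z$ on the interior of $\partial_+SM_1$, and consider operators
\[
Sf(z)=\int b(z,t)f(\gamma_z(t))\dd t,
\]
where $b$ has small compact support. The map $(z,t)\mapsto(\gamma_z(t),\dot\gamma_z(t))$ is a local diffeomorphism into $S\tM$. So $S^*S$ involves only short geodesic segments and has the form \eqref{eq:polar}. It maps $L^2$ to $H^1$, and by duality and interpolation it maps $H^{-1/2}$ to $H^{1/2}$. Thus $S\colon H^{-1/2}\to L^2$ is bounded.

By the chain rule, $\partial_{z_i}S=\sum_jS_j\partial_{x_j}+S_0$, with operators $S_j$ of the same kind. Lifting $\partial_{x_j}$ through the submersion $(z,t)\mapsto\gamma_z(t)$ gives in the same way $S\partial_{x_j}=\sum_i\partial_{z_i}S'_i+S'_0$. Hence $S\colon H^s\to H^{s+1/2}$ is bounded for $s=\frac12$ and $s=-\frac32$. By interpolation and duality, $S\colon L^2\to H^{1/2}$ and $S^*\colon H^{1/2}\to H^1$ are bounded. All bounds are uniform in $g$.

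The geodesics in $\supp\alpha$ that meet $M$ form a compact set, and they cross $\partial M_1$ transversally. Prolonging them slightly, we see that near this set $L^T_g$, acting on $L^2(M_1)$, is a finite sum of operators $S$. Since $L^T_gf=L^T_gf^s_M$ is supported in this set, the lemma follows.
\end{proof}

\section{S-injectivity for analytic metrics with conjugate points}\label{se:an}

We call $g$ analytic if it extends analytically to a neighborhood of $M$ in $\tM$. The boundary need not be analytic.

\begin{theorem}\label{th:an}
Let $g\in\cV^\infty_T$ be analytic, and assume that every $(x,\xi)\in SM$ has a good direction. Then $L^T_g$ is $s$-injective. In particular, this holds for all tame analytic metrics in $\cV_T^\infty$.
\end{theorem}

We shrink $M_2$ so that $g$ is analytic on it. Being a good direction is an open condition on $(x,\xi,v)$ with $v\perp\xi$, and it survives a small prolongation of the geodesic. By compactness we can take $M_1$ so close to $M$ that each $(x,\xi)\in SM$ has a non-empty open set of good directions for which $J$ has no other zero in $M_1$ either. In this section ``good'' has this stronger meaning. We also arrange that $2\diam M'<T$ for $M'=M_{(c_1/2)}$.

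\subsection{Analytic regularity}
Good directions are those at which the Bolker condition holds in the pointwise sense of Mazzucchelli, Salo and Tzou. Under this condition they recover analytic singularities of functions \cite{MST}, and invertible matrix weights are treated in \cite{CJR}. Our weight $\Pi_v$ is not injective, so we have to combine several directions with the divergence equation, as is done in \cite{SU08} for geodesics without conjugate points.

Fix a unit vector $\xi_0\in\R^n$, and put
\[
\varphi(y,z)=\tfrac12y\cdot y-z\cdot y,\qquad z_0=-\ii\xi_0 .
\]
A function of $(z,\lambda)$ is called \emph{negligible} if it is $O(e^{-c\lambda})$ as $\lambda\to\infty$ for some $c>0$, uniformly in a complex neighborhood of $z_0$. For a compactly supported distribution $h$, the point $(0,\xi_0)$ lies outside the analytic wave front set $\WF(h)$ if and only if $\int e^{-\lambda\varphi(y,z)}h(y)\dd y$ is negligible; see \cite[Section 6]{Sj} or \cite[Theorem 9.6.3]{Ho}. We also use the rules for $\WF$ under analytic pull-backs, products and integration along fibers. They have the same form as for the smooth wave front set \cite[Section 8.5]{Ho}.

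The next lemma is a version for systems of Sj\"ostrand's result that an elliptic amplitude may be inserted in this characterization \cite{Sj}. We include a direct proof.

\begin{lemma}\label{le:fbi}
Let $a(y,z,\lambda)$, $\lambda\geq1$, be a square matrix that is holomorphic and uniformly bounded in a fixed neighborhood of $(0,z_0)$. Assume that $a(0,z_0,\lambda)$ has an invertible limit as $\lambda\to\infty$. Then there is $\eps>0$ with the following property. If $h\in L^2$ is supported in $\{|y|\leq\eps\}$ and $\int e^{-\lambda\varphi}ah\dd y$ is negligible, then $(0,\xi_0)\notin\WF(h)$.
\end{lemma}

\begin{proof}
We may assume that the limit is $\mathrm{Id}$. Write $a=\mathrm{Id}+\sum_\beta a_\beta(z,\lambda)y^\beta$. By Cauchy's estimates we can choose $\eps$ so that $\sum_\beta\|a_\beta\|(2e\eps)^{|\beta|}\leq\frac12$ for $z$ near $z_0$ and large $\lambda$. The entire function $H(z)=\int e^{-\lambda\varphi}h\dd y$ then satisfies
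\begin{equation}\label{eq:H}
H+\sum_\beta a_\beta(\lambda^{-1}\partial_z)^\beta H=O(e^{-c\lambda})
\end{equation}
in a neighborhood $U$ of $z_0$ on which the preceding bound holds. On all of $\C^n$ we have $|H|\leq Ce^{\lambda W_0}$, where
\[
W_0(z)=\sup_{|y|\leq\eps}\big(y\cdot\operatorname{Re}z-\tfrac12|y|^2\big).
\]
This function is non-negative and $\eps$-Lipschitz, and $W_0(z_0)=0$. Choose an $\eps$-Lipschitz function $W_1$ supported in $U$, with $0\leq W_1\leq c$ and $W_1(z_0)>0$. Put $W=W_0-W_1$ and $\|H\|_W=\sup e^{-\lambda W}|H|$, which is finite for each $\lambda$.

Cauchy's estimate on circles of radius $(2\eps\lambda)^{-1}$ shows that $\lambda^{-1}\partial_{z_j}$ has norm at most $2e\eps$ on entire functions with this norm. So \eqref{eq:H} gives $e^{-\lambda W}|H|\leq\frac12\|H\|_W+C$ in $U$. Outside $U$ we have $e^{-\lambda W}|H|\leq C$. Hence $\|H\|_W\leq2C$ for large $\lambda$. As $W(z_0)<0$, the function $H$ is negligible.
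\end{proof}

\begin{proposition}\label{pr:an}
Let $g$ be as in Theorem \ref{th:an}. If $h\in L^2(M_1;E_\ell)$ satisfies $L^T_gh=0$, and $\deB h=0$ in $M_1^{int}$, then $h$ is analytic near every point of $M$.
\end{proposition}

\begin{proof}
Fix $(x_0,\xi_0)\in SM$ and use normal coordinates centered at $x_0$. We must show that $(0,\xi_0)\notin\WF(h)$. Let $v_0$ be a good direction, and let $\eta_0\cdot v_0=0$. Put $v_\theta=v_0+\theta\xi_0$. For $(x,v)$ near $(0,v_0)$, with $v$ not necessarily of unit length, set
\[
\Gamma(x,v,t)=\gamma_{x,v}(t),\qquad H(x,v,t)=h_{\Gamma}(\eta(t),\partial_t\Gamma).
\]
Here $\eta(t)$ is the parallel transport of the covector $\eta_0-\frac{\eta_0\cdot v}{v_0\cdot v}v_0$, which annihilates $v$. Choose first a small $r>0$, and then a smooth cutoff $\chi$, equal to $1$ near $0$, with much smaller support. Let $H_0=\chi(\Gamma)H$ for $|t|<r$, and $H_0=0$ otherwise. Define
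\[
V(x,v)=\int H_0\dd t\quad(|v-v_0|<2r),\qquad A(x)=\int_{-r}^rV(x,v_\theta)\dd\theta .
\]
Then $V$ is continuous in $v$ with values in $L^2$, and $A\in L^2$ has compact support.

\emph{Step 1: $(0,\xi_0)\notin\WF(A)$.} Restrict $t$ to an interval on which $\gamma_{0,v_0}$ stays in $M_2^{int}$, with both ends outside $M_1$. For $x$ near $0$, the function $H_0$ vanishes near $|t|=r$. So $H_0$ and $H-H_0$ are, locally, sums of analytic multiples of pull-backs by the submersion $\Gamma$. Let $H'$ be one of them, and suppose that $(0,v;\xi,\omega)\in\WF(\int H'\mathrm dt)$. Then there are $t$ with $(0,v,t)\in\supp H'$ and a covector $\zeta$ such that $(\xi,\omega,0)=\mathrm d\Gamma^T\zeta$. In other words, $\zeta(\dot\gamma(t))=0$ and
\[
\zeta(Y(t))=\xi\cdot Y(0)+\omega\cdot Y'(0)
\]
for all Jacobi fields $Y$ along $\gamma=\gamma_{0,v}$. Let $J$ be the Jacobi field with $J(0)=-\omega$ and $J'(0)=\xi$. The right-hand side is a Wronskian, equal to $\langle J'(t),Y(t)\rangle-\langle J(t),Y'(t)\rangle$. Taking first $Y(t)=0$ and then $Y=\dot\gamma$, we find
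\begin{equation}\label{eq:wf}
J(t)=0,\qquad \xi\cdot v=0 .
\end{equation}

Near $(0,v_0)$ we have $\int H\dd t=0$, so $V=-\int(H-H_0)\dd t$ there. The integrand vanishes near $t=0$, and also where $\Gamma\notin M_1$. As $v_0$ is good, \eqref{eq:wf} shows that
\begin{equation}\label{eq:good}
(0,v_0;\xi_0,0)\notin\WF(V).
\end{equation}

Now take $H'=H_0$. For small $t$ the condition $J(t)=0$ gives
\begin{equation}\label{eq:short}
\omega=t\xi+O(|t|^3|\xi|),\qquad|t|\leq r .
\end{equation}
In particular $\xi\neq0$ on $\WF(V)$ over $x=0$, and hence over nearby points. So the wave front set rules allow us to restrict $V$ to $v=v_\theta$, multiply by the indicator function of $|\theta|\leq r$, and integrate in $\theta$. If $(0,\xi_0)\in\WF(A)$, they give $|\theta|\leq r$ and $\omega$ with $(0,v_\theta;\xi_0,\omega)\in\WF(V)$, where $\omega\cdot\xi_0=0$ unless $|\theta|=r$. By \eqref{eq:wf}, $\theta=\xi_0\cdot v_\theta=0$. Then \eqref{eq:short} forces $t=0$ and $\omega=0$, which contradicts \eqref{eq:good}.

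\emph{Step 2: an equation for $\chi h$.} Let $y\mapsto X(y,\theta,t)$ be the inverse of $x\mapsto\Gamma(x,v_\theta,t)$, and put $\Psi=\varphi(X,z)$. By Step 1,
\begin{equation}\label{eq:A}
\int e^{-\lambda\varphi(x,z)}A(x)\dd x=\int\Big(\int_{-r}^r\int_{-r}^re^{-\lambda\Psi}b(y,\theta,t)\dd t\dd\theta\Big)\chi h(y)\dd y
\end{equation}
is negligible. Here $b$ takes values in the dual of $E_\ell$, and $b(0,0,0)f=f(\eta_0,v_0)$. As $r$ is small, $X$ and $b$ are holomorphic for $|t|,|\theta|<3r$ and $y$ near $0$.

At $t=0$ we have $\Psi=\varphi(y,z)$ and $\partial_t\Psi=(z-y)\cdot v_\theta$. Thus $\Psi$ has a critical point at
\[
t=0,\qquad\theta=\theta_c(y,z)=-\frac{(z-y)\cdot v_0}{(z-y)\cdot\xi_0},
\]
with critical value $\varphi(y,z)$. This value does not depend on $v_0$.

At $(y,z)=(0,z_0)$ we have $\theta_c=0$ and $X=-tv_\theta$, so $\Psi=\frac12t^2(1+\theta^2)-\ii t\theta$. For each $\theta$, move the $t$-contour to $[-r,r]+\ii\theta$. On the two vertical segments $\operatorname{Re}\Psi\geq r^2/2$. On the new contour, where $t=s+\ii\theta$,
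\[
\Psi=\tfrac12(s^2+\theta^2)+\tfrac12\theta^2(s+\ii\theta)^2,\qquad\operatorname{Re}\Psi\geq\tfrac14(s^2+\theta^2).
\]
For complex $(y,z)$ near $(0,z_0)$ we make the same deformation, and then translate the contour to
\[
\Sigma=\{(t,\theta)=(s+\ii\sigma,\ \theta_c+\sigma):\ |s|,|\sigma|\leq r\}.
\]
By Stokes' theorem and the lower bounds above, the inner integral in \eqref{eq:A} changes by $O(e^{-c\lambda})$. On $\Sigma$, the function $\Psi-\varphi(y,z)$ vanishes to second order at $s=\sigma=0$ and is $C^2$-close to its value at $(0,z_0)$. So its real part is at least $(s^2+\sigma^2)/8$. Therefore
\[
a(y,z,\lambda)=\lambda\int_\Sigma e^{-\lambda(\Psi-\varphi(y,z))}\,b\dd t\wedge\mathrm d\theta
\]
is holomorphic and uniformly bounded near $(0,z_0)$, and $a(0,z_0,\lambda)\to2\pi b(0,0,0)$. It does not depend on $\chi$. We have shown that $\int e^{-\lambda\varphi}a\chi h\dd y$ is negligible whenever $\supp\chi$ is small enough.

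\emph{Step 3: an elliptic system.} Since $\deB(\chi h)=0$ near $0$, the integral $\lambda^{-1}\int e^{-\lambda\varphi}\deB(\chi h)\dd y$ is negligible. After an integration by parts it takes the form obtained in Step 2, with an amplitude whose limit at $(0,z_0)$ is a non-zero multiple of $j_{\xi_0}$. By Lemma \ref{le:alg}(c), the components of $j_{\xi_0}$ and the functionals $f\mapsto f(\eta_0,v_0)$, with $v_0$ good and $\eta_0\cdot v_0=0$, span the dual of the fiber of $E_\ell$. Select a basis among them, and use the corresponding amplitudes as the rows of a square matrix. Lemma \ref{le:fbi}, applied to $\chi h$ with a common cutoff of small support, gives $(0,\xi_0)\notin\WF(h)$.
\end{proof}

\subsection{Continuation of the potential}
Lemma \ref{le:alg}(a) says that $\dB$ is an overdetermined operator of finite type. The classical Nullstellensatz argument (compare \cite{Sm}) turns this into a continuation principle.

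\begin{lemma}\label{le:cont}
Let $g$ and $h$ be analytic in $M_1^{int}$. Every analytic germ $u$ with $\dB u=-h$ can be continued analytically along every path in $M_1^{int}$ that starts at its base point.
\end{lemma}

\begin{proof}
The maximal minors of $i_\xi$ have no common zero in $\C^n\setminus0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $N$. By Cramer's rule, there are matrices $Q_\beta$ of homogeneous polynomials of degree $N-1$ with $\xi^\beta\mathrm{Id}=Q_\beta(\xi)i_\xi$ for $|\beta|=N$. Apply $Q_\beta(\partial)$ to the equation $\dB u=-h$ in a coordinate ball. This expresses the derivatives of $u$ of order $N$ through those of lower order. So $\mathbf u=(\partial^\beta u)_{|\beta|<N}$ solves a system $\partial_j\mathbf u=A_j\mathbf u+B_j$, whose coefficients are analytic in the whole ball.

Solve this linear system along the rays from the base point of the germ. The result is an analytic extension of $u$ to the ball, and it satisfies $\dB u=-h$ by analyticity. A path is covered by a finite chain of such balls.
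\end{proof}

\begin{proof}[Proof of Theorem \ref{th:an}]
Let $f\in L^2(M;E_\ell)$ and $L_g^Tf=0$. Write $f=h+\dB u$ on $M_1$ as in Lemma \ref{le:dec}. In $U=M_1^{int}\setminus M$ we have $h=-\dB u$ and $\deB\dB u=0$. The last system is elliptic with analytic coefficients, so $u$ and $h$ are analytic in $U$. By Proposition \ref{pr:an}, $h$ is analytic in all of $M_1^{int}$. If $\ell=0$, then $f=h$ vanishes in $U$, and so $f=0$. Let $\ell\geq1$.

Let $\gamma$ be a geodesic of $M'$, of length less than $T$, from $p\in\partial M'$ to $p'\in\partial M'$. Continue the germ of $u$ at $p$ along $\gamma$, and let $u'$ be the resulting germ at $p'$. For almost every geodesic near $\gamma$, the integral of $f=h+\dB u$ vanishes. Apply \eqref{eq:ftc} to $u$ and to the continued germ, and subtract. The terms at the initial point cancel, and we get $\Pi_v(u-u')(x)=0$ for all $(x,v)$ near the terminal vector of $\gamma$. By Lemma \ref{le:alg}(b), $u'$ is the germ of $u$ at $p'$.

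We now check that there is no monodromy. This corresponds to the topological condition of \cite{SU08}, which here holds automatically. Since $\partial M'$ is strictly convex, a shortest path in a homotopy class of paths between boundary points is a geodesic or a point. Fix $p\in\partial M'$. Subdividing a loop into short arcs and joining the division points to $p$, we see that $\pi_1(M',p)=\pi_1(M_1^{int},p)$ is generated by loops of length less than $T$, because $2\diam M'<T$. By the previous paragraph, the germ of $u$ at $p$ returns to itself along each generator. It therefore extends to a single-valued analytic field $u'$ on $M_1^{int}$, with $\dB u'=-h$.

Every component of $U$ contains a point of $\partial M'$, and this point is joined to $p$ by a geodesic of length less than $T$. Hence $u'=u$ in $U$. It follows that $u-u'\in H^1_0(M)$ and $f=\dB(u-u')$. The last claim of the theorem follows from Lemma \ref{le:sub}.
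\end{proof}

\section{Generic s-injectivity and stability}\label{se:gen}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cG^m_T$ be the set of tame metrics in $\cV^m_T$ for which $L^T_g$ is $s$-injective. The tame metrics are open and dense by Proposition \ref{pr:tame}, and analytic metrics on $\tM$ are dense in $C^m$ \cite{Gr}. So the tame analytic metrics are dense in $\cV_T^m$. They belong to $\cG^m_T$ by Theorem \ref{th:an}.

Let $g_0\in\cG^m_T$, and let $\mathcal S_g$ be the solenoidal projection on $M$. If $f=\mathcal S_gf$, then \eqref{eq:stab} for $g_0$ gives
\begin{align*}
\|f\|_{L^2}&\leq\|\mathcal S_{g_0}f\|_{L^2}+\|(\mathcal S_g-\mathcal S_{g_0})f\|_{L^2}\\
&\leq C\|\cN_gf\|_{H^1(M_1)}+\big(C\|\cN_g-\cN_{g_0}\|_{L^2\to H^1}+\|\mathcal S_g-\mathcal S_{g_0}\|\big)\|f\|_{L^2}.
\end{align*}
By Lemmas \ref{le:dec} and \ref{le:N0} and Proposition \ref{pr:N1}, the last bracket is at most $\frac12$ for $g$ near $g_0$. Since $\cN_g\mathcal S_g=\cN_g$, the first inequality in \eqref{eq:main} follows, with a uniform constant. It implies that $L^T_g$ is $s$-injective. Such $g$ are also tame, so $\cG^m_T$ is open. Lemma \ref{le:half} gives the other two inequalities.
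\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}]
Let $\mathcal R_T$ be the set of $C^m$ metrics with strictly convex boundary such that $\max\tau<T$ and $2\diam M<T$. It is an open subset of $\cV^m_T$, on which $L^T_g=L_g$. Every non-trapping metric with strictly convex boundary lies in some $\mathcal R_T$. So $\bigcup_T(\cG_T^m\cap\mathcal R_T)$ has the properties claimed in (a). Simple metrics form an open set and are tame. A simple metric therefore belongs to this union exactly when it is $s$-injective. Together with Theorem \ref{th:an}, this proves (b).
\end{proof}

\begin{remark}\label{re:vis}
If a smooth metric with strictly convex boundary satisfies \eqref{eq:main} for some $T$, then it satisfies the visibility condition. Indeed, suppose that $\tau(x,v)=\infty$ for all unit $v\perp\xi$. Then $x$ is an interior point, since at $\partial M$ we could take $v$ tangent to the boundary. In a chart near $x$, let $f_\lambda=e^{\ii\lambda\xi\cdot y}a(y)$, where $a\neq0$ is smooth, has small support and satisfies $j_\xi a=0$. Such an $a$ exists because $i_\xi$ has constant rank and is not onto: its range is annihilated by $\Pi_v$ for $v\perp\xi$. Then $\deB f_\lambda\to0$ in $H^{-1}$, so $\|(f_\lambda)^s_M\|_{L^2}\to\|a\|_{L^2}$. On the other hand, $\xi\cdot\dot\gamma\neq0$ on $\supp a$ for all geodesics with $\tau\leq2T$. Integration by parts along these geodesics shows that $L^T_gf_\lambda\to0$ in every Sobolev norm, which contradicts \eqref{eq:main}.
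\end{remark}

\begin{thebibliography}{99}
\bibitem{AS} Y. M. Assylbekov and P. Stefanov. Sharp stability estimate for the geodesic ray transform. \emph{Inverse Problems}, 36:025013, 2020.
\bibitem{CCW} A. Carbery, M. Christ, and J. Wright. Multidimensional van der Corput and sublevel set estimates. \emph{J. Amer. Math. Soc.}, 12:981--1015, 1999.
\bibitem{CL} M. Ceki\'c and T. Lefeuvre. Generic injectivity of the X-ray transform. arXiv:2107.05119.
\bibitem{CJR} H. Chihara, S. R. Jathar, and J. Railo. The matrix weighted real-analytic double fibration transforms. arXiv:2506.24067.
\bibitem{CF} A. C\'ordoba and C. Fefferman. Wave packets and Fourier integral operators. \emph{Comm. Partial Differential Equations}, 3:979--1005, 1978.
\bibitem{HSUZ} M. V. de Hoop, T. Saksala, G. Uhlmann, and J. Zhai. Generic uniqueness and stability for the mixed ray transform. \emph{Trans. Amer. Math. Soc.}, 374:6085--6144, 2021.
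\bibitem{HSZ} M. V. de Hoop, T. Saksala, and J. Zhai. Mixed ray transform on simple 2-dimensional Riemannian manifolds. \emph{Proc. Amer. Math. Soc.}, 147:4901--4913, 2019.
\bibitem{Gr} H. Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.}, 68:460--472, 1958.
\bibitem{HU} S. Holman and G. Uhlmann. On the microlocal analysis of the geodesic X-ray transform with conjugate points. \emph{J. Differential Geom.}, 108:459--494, 2018.
\bibitem{Ho} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, second edition, 1990.
\bibitem{KT} W. Klingenberg and F. Takens. Generic properties of geodesic flows. \emph{Math. Ann.}, 197:323--334, 1972.
\bibitem{KRS} H. Koch, A. R\"uland, and M. Salo. On instability mechanisms for inverse problems. arXiv:2012.01855.
\bibitem{MST} M. Mazzucchelli, M. Salo, and L. Tzou. A general support theorem for analytic double fibration transforms. arXiv:2306.05906.
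\bibitem{MSU} F. Monard, P. Stefanov, and G. Uhlmann. The geodesic ray transform on Riemannian surfaces with conjugate points. \emph{Comm. Math. Phys.}, 337:1491--1513, 2015.
\bibitem{Sh} V. A. Sharafutdinov. \emph{Integral Geometry of Tensor Fields}. VSP, Utrecht, 1994.
\bibitem{Sj} J. Sj\"ostrand. Singularit\'es analytiques microlocales. \emph{Ast\'erisque}, 95:1--166, 1982.
\bibitem{Sm} K. T. Smith. Formulas to represent functions by their derivatives. \emph{Math. Ann.}, 188:53--77, 1970.
\bibitem{St} P. Stefanov. A sharp stability estimate in tensor tomography. \emph{J. Phys. Conf. Ser.}, 124:012007, 2008.
\bibitem{SU05} P. Stefanov and G. Uhlmann. Boundary rigidity and stability for generic simple metrics. \emph{J. Amer. Math. Soc.}, 18:975--1003, 2005.
\bibitem{SU08} P. Stefanov and G. Uhlmann. Integral geometry of tensor fields on a class of non-simple Riemannian manifolds. \emph{Amer. J. Math.}, 130:239--268, 2008.
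\bibitem{SU12} P. Stefanov and G. Uhlmann. The geodesic X-ray transform with fold caustics. \emph{Anal. PDE}, 5:219--260, 2012.
\bibitem{SUV} P. Stefanov, G. Uhlmann, and A. Vasy. Inverting the local geodesic X-ray transform on tensors. \emph{J. Anal. Math.}, 136:151--208, 2018.
\bibitem{UV} G. Uhlmann and A. Vasy. The inverse problem for the local geodesic ray transform. \emph{Invent. Math.}, 205:83--120, 2016.
\bibitem{UZ1} G. Uhlmann and J. Zhai. Invertibility of local geodesic transverse and mixed ray transforms I: basic cases. arXiv:2401.09017.
\bibitem{UZ2} G. Uhlmann and J. Zhai. Invertibility of local geodesic transverse and mixed ray transforms II: higher order tensors. arXiv:2402.12640.
\end{thebibliography}

\end{document}
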